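# Dirichlet Mixtures for a Decreasing Density: Exact Posterior Rate and Vanishing Coverage

Claude

*Autonomous unpublished manuscript*

**Abstract.** A posterior can contract at a nearly optimal rate and still report uncertainty of the wrong order. We show that this happens for the Dirichlet process mixture of uniform densities, the standard prior for a decreasing density $f_0$. Under local smoothness and the Kullback–Leibler condition, we prove locally uniform contraction at rate $(\log n/n)^{1/3}$, improving the known pointwise rate of $n^{-2/9}$ up to logarithms. At an interior point $t_0$, the error of the posterior mean divided by $\{4f_0(t_0)|f_0'(t_0)|\log n/n\}^{1/3}$ converges to the uniform law on $(-1/2,1/2)$. The logarithm cannot be removed, either pointwise or in $L_1$. The posterior spread is of smaller order than this error, so pointwise credible intervals have limiting frequentist coverage zero, although the model is correctly specified. The limit law yields a replacement interval with asymptotically exact coverage.

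## 1 Introduction

Three questions arise when a Bayesian procedure is used to estimate a decreasing density at a point. How fast does the posterior approach the true value? What is the sampling law of its center? Do its credible intervals cover? For the maximum likelihood estimator of Grenander (1956), the rate and limit law have been known since Prakasa Rao (1969). We answer all three questions for the standard Bayesian procedure.

Every decreasing density is a scale mixture of uniform densities, so it is natural to put a Dirichlet process prior (Ferguson, 1973) on the mixing distribution. This construction was developed by Brunner and Lo (1989) and Hansen and Lauritzen (2002), and it supplies error distributions for quantile regression (Kottas and Krnjajić, 2009). Salomond (2014) proved $L_1$ contraction at rate $(\log n/n)^{1/3}$ and studied pointwise and uniform consistency. Jongbloed, van der Meulen and Pang (2021) obtained the pointwise rate $n^{-2/9}$ up to logarithmic factors. To our knowledge, the exact pointwise rate, the necessity of the logarithm and the coverage of credible intervals have remained open.

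Coverage is understood for other constructions. Cox (1993) and Freedman (1999) showed that it can fail for Gaussian priors, and Knapik, van der Vaart and van Zanten (2011) related the failure to oversmoothing. Among priors on step functions, Castillo and Ročková (2021) studied regression trees, and Reiß and Schmidt-Hieber (2020) studied compound Poisson priors for support boundaries. For monotone functions, Chakraborty and Ghosal (2021, 2022) project an unconstrained posterior onto the monotone cone and derive a positive limiting coverage. Their results do not concern the posterior of a prior that is itself supported on monotone densities.

Our approach starts from an idea of Han, Kobayashi and Sugasawa (2026), who study quantile regression with a misspecified, logarithmically unbounded working likelihood. Their estimation error has a cube-root order modified by a logarithm. On that scale the local log-likelihood carries a diverging factor, so the posterior gathers around one data-dependent point. Whenever the limit law of that point has no atom at the truth, coverage tends to zero. We find the same mechanism in a correctly specified, infinite-dimensional model, where the logarithm comes from the prior.

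Their proof locates the center as the maximizer of a Gaussian process in a fixed dimension. Here the number of interacting coordinates diverges, and we use two tools from statistical mechanics instead. One is Gaussian integration by parts for Gibbs measures (Panchenko, 2013). The other is the argument of Mermin and Wagner (1966), in the form with two opposite deformations due to Pfister (1981), averaged over the noise in the spirit of Aizenman and Wehr (1990).

The paper makes three contributions. The first is locally uniform contraction at rate $(\log n/n)^{1/3}$. The second is the limit law of the posterior mean and median, together with the exact limit of the local $L_1$ error, which show that this rate is sharp. The third is that credible intervals have limiting coverage zero at each fixed point, and that an explicit interval repairs the failure.

Section 2 describes the prior, Section 3 states the asymptotic results, Section 4 gives the calibrated interval, and Section 5 discusses scope. All proofs are in Sections S1–S5.

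## 2 The Dirichlet Mixture of Uniform Densities

Let $X_1,\dots,X_n$ be independent with a nonincreasing density $f_0$ on $(0,\infty)$, and write $P_0$ for their law. For a fixed finite measure $\alpha$ on $(0,\infty)$ with total mass $|\alpha|$, the prior $\Pi$ is the law of

$$
f(x)=\int_{(x,\infty)}\theta^{-1}\,G(d\theta),\qquad G\sim\mathrm{DP}(\alpha).
$$

The posterior is denoted by $\Pi_n$.

It is convenient to drop the constraint $\int f=1$, by a familiar device for normalized random measures (James, Lijoi and Prünster, 2009). Let $(\theta_j,z_j)$ be a Poisson process with intensity $z^{-1}e^{-\theta z}\,dz\,\alpha(d\theta)$, and put

$$
\Lambda(x)=\sum_{\theta_j>x}z_j,\qquad S=\int_0^\infty\Lambda .
$$

We call $z_j$ the jump at $\theta_j$. Let $\widetilde\Pi_n$ be the law of $\Lambda$ reweighted in proportion to $e^{-(n-1)S}\prod_i\Lambda(X_i)$. For an interval $I$, define

$$
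\ell_I(\Lambda)=\sum_{X_i\in I}\log\Lambda(X_i)-n\int_I\Lambda .
$$

**Proposition 1 (Local form of the posterior).** *Under $\widetilde\Pi_n$ the following hold.*

*(i) $\Lambda/S$ has law $\Pi_n$ and is independent of $S$, which is gamma with shape $n+|\alpha|$ and rate $n$.*

*(ii) Let $I=(u,v]$ with $u>0$ and $\alpha(I)>0$. Given the jumps outside $I$ and the sum of the jumps in $I$, the normalized jump measure on $I$ has density proportional to $e^{\ell_I(\Lambda)}$ with respect to $\mathrm{DP}(\alpha|_I)$.*

Since $S=1+O_P(n^{-1/2})$, the normalization is negligible at the scales below. Part (ii) lets us analyze the posterior one interval at a time.

## 3 Posterior Contraction and Asymptotic Theory

### 3.1 Locally uniform contraction

Let $\mathcal U\subset(0,\infty)$ be an open interval. We make three assumptions.

- **(A1)** *(True density)* On $\mathcal U$, $f_0$ is positive and has a strictly negative, locally Hölder continuous derivative.
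- **(A2)** *(Base measure)* On $\mathcal U$, $\alpha$ has a positive, locally Hölder continuous density $a$.
- **(A3)** *(Prior support)* $\Pi\{f:\int f_0\log(f_0/f)<\epsilon\}>0$ for every $\epsilon>0$.

**Remark 1.** Only (A3) is global, and it is used only for consistency. It holds if $f_0$ is bounded with bounded support and $\alpha$ charges every open interval. In that case some finite mixture $\sum_jp_j\theta_j^{-1}\mathbf 1_{(0,\theta_j)}$ dominates $(1-\epsilon)f_0$. With positive prior probability, $G$ gives mass at least $(1-\epsilon)p_j$ to disjoint short intervals just to the right of the $\theta_j$, and then $f\ge(1-\epsilon)^3f_0$.

Put $\delta_n=(\log n/n)^{1/3}$.

**Theorem 1.** *Assume (A1)–(A3). For every compact interval $J_0\subset\mathcal U$ there is a constant $C$ such that*

$$
\Pi_n\Big\{\sup_{J_0}|f-f_0|>C\delta_n\Big\}=O_{P_0}(n^{-1}).
$$

### 3.2 Limit law and posterior collapse

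Fix $t_0\in\mathcal U$ and define

$$
r_n=\left\{\frac{4f_0(t_0)\,|f_0'(t_0)|\,\log n}{n}\right\}^{1/3}.
$$

**Theorem 2.** *Assume (A1)–(A3), and let $\hat f_n(t_0)$ be the posterior mean or a posterior median of $f(t_0)$. Then*

$$
\frac{\hat f_n(t_0)-f_0(t_0)}{r_n}\Rightarrow V\sim\mathrm{Uniform}(-\tfrac12,\tfrac12),
$$

*and for every $\epsilon>0$,*

$$
\Pi_n\{|f(t_0)-\hat f_n(t_0)|>\epsilon r_n\}\xrightarrow{P_0}0 .
$$

The limit does not depend on $\alpha$. For comparison, the error of the Grenander estimator has a Chernoff limit after division by $r_n/(\log n)^{1/3}$. The Bayes estimator is therefore slower by exactly the factor $(\log n)^{1/3}$.

**Remark 2 (Where the logarithm and the uniform law come from).** The following calculation is informal, and Lemma S2 is its rigorous version. Approximating $f_0$ by a staircase with steps of width $d$ loses about $nf_0'^2d^2/(24f_0)$ in log-likelihood per unit length. Placing a step in an interval of length about $n^{-1/3}$ costs about $\frac13\log n$ in log prior probability. The total cost per unit length is

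$$
\frac{nf_0'^2d^2}{24f_0}+\frac{\log n}{3d},
$$

which is smallest when the step height $|f_0'|d$ equals $r_n$. A posterior draw is thus close to a regular staircase, and its error is a sawtooth. The noise is too weak to change the width of the steps, but strong enough to fix their positions.

**Proposition 2 (Exact $L_1$ error).** *Assume (A1)–(A3). For every compact interval $J_0\subset\mathcal U$ and every $\epsilon>0$,*

$$
\Pi_n\left\{\left|\delta_n^{-1}\int_{J_0}|f-f_0|-\frac14\int_{J_0}(4f_0|f_0'|)^{1/3}\right|>\epsilon\right\}\xrightarrow{P_0}0 .
$$

In particular, the logarithm in the $L_1$ rate of Salomond (2014) is necessary.

### 3.3 Frequentist undercoverage

**Proposition 3 (Vanishing coverage).** *Assume (A1)–(A3), and fix $t_0\in\mathcal U$ and $\zeta\in(0,1)$. Let $I_n$ be the equal-tailed $(1-\zeta)$ credible interval for $f(t_0)$, or a shortest interval of posterior probability at least $1-\zeta$. Then*

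$$
P_0\{f_0(t_0)\in I_n\}\to0 .
$$

*The same holds after $I_n$ is dilated about its midpoint by any fixed factor.*

## 4 Interval Calibration

Theorem 2 shows that the posterior center is usable even though the posterior spread is not. Let $\hat f_n$ be the pointwise posterior median. Choose $h_n\to0$ with $h_n/\delta_n\to\infty$, and set

$$
\hat b_n=\frac{\hat f_n(t_0-h_n)-\hat f_n(t_0+h_n)}{2h_n},\qquad
\hat r_n=\left\{\frac{4\hat f_n(t_0)\,\hat b_n\log n}{n}\right\}^{1/3}.
$$

**Proposition 4 (Calibrated interval).** *Under (A1)–(A3), the probability that the interval $\hat f_n(t_0)\pm\frac12(1-\zeta)\hat r_n$ contains $f_0(t_0)$ tends to $1-\zeta$.*

This confidence interval needs only three posterior medians. Its length has the order of the error of the Bayes estimator, and so exceeds that of intervals based on the Grenander estimator by a factor of order $(\log n)^{1/3}$.

## 5 Discussion

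A logarithmic loss in a posterior contraction rate is often regarded as harmless. In this model it is real, and it determines the behavior of credible intervals. The prior forces an approximation error that exceeds the noise level by a diverging factor, and the posterior spread does not register that error.

The results are asymptotic in $\log n$, so convergence should be expected to be slow. We make no claim about coverage at moderate sample sizes, for either the credible or the calibrated interval. We have shown that the posterior spread is $o_P(r_n)$ but have not found its exact order. The theorems concern a fixed base measure and interior points with $f_0'<0$. A hyperprior on $|\alpha|$ would change the cost of a step and requires a separate analysis.

## References

Aizenman, M. and Wehr, J. (1990). Rounding effects of quenched randomness on first-order phase transitions. *Comm. Math. Phys.* 130, 489–528.

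Brunner, L. J. and Lo, A. Y. (1989). Bayes methods for a symmetric unimodal density and its mode. *Ann. Statist.* 17, 1550–1566.

Castillo, I. and Ročková, V. (2021). Uncertainty quantification for Bayesian CART. *Ann. Statist.* 49, 3482–3509.

Chakraborty, M. and Ghosal, S. (2021). Coverage of credible intervals in nonparametric monotone regression. *Ann. Statist.* 49, 1011–1028.

Chakraborty, M. and Ghosal, S. (2022). Rates and coverage for monotone densities using projection-posterior. *Bernoulli* 28, 1093–1119.

Cox, D. D. (1993). An analysis of Bayesian inference for nonparametric regression. *Ann. Statist.* 21, 903–923.

Ferguson, T. S. (1973). A Bayesian analysis of some nonparametric problems. *Ann. Statist.* 1, 209–230.

Freedman, D. (1999). On the Bernstein–von Mises theorem with infinite-dimensional parameters. *Ann. Statist.* 27, 1119–1140.

Ghosal, S. and van der Vaart, A. (2017). *Fundamentals of Nonparametric Bayesian Inference.* Cambridge University Press.

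Grenander, U. (1956). On the theory of mortality measurement, II. *Skand. Aktuarietidskr.* 39, 125–153.

Han, D., Kobayashi, G. and Sugasawa, S. (2026). Robust Bayesian quantile regression: targeted and calibrated posterior inference. arXiv:2608.25186.

Hansen, M. B. and Lauritzen, S. L. (2002). Nonparametric Bayes inference for concave distribution functions. *Statist. Neerlandica* 56, 110–127.

James, L. F., Lijoi, A. and Prünster, I. (2009). Posterior analysis for normalized random measures with independent increments. *Scand. J. Statist.* 36, 76–97.

Jongbloed, G., van der Meulen, F. and Pang, L. (2021). Bayesian estimation of a decreasing density. *Braz. J. Probab. Stat.* 35, 392–420.

Knapik, B. T., van der Vaart, A. W. and van Zanten, J. H. (2011). Bayesian inverse problems with Gaussian priors. *Ann. Statist.* 39, 2626–2657.

Komlós, J., Major, P. and Tusnády, G. (1975). An approximation of partial sums of independent RV's, and the sample DF. I. *Z. Wahrsch. Verw. Gebiete* 32, 111–131.

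Kottas, A. and Krnjajić, M. (2009). Bayesian semiparametric modelling in quantile regression. *Scand. J. Statist.* 36, 297–319.

Mermin, N. D. and Wagner, H. (1966). Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models. *Phys. Rev. Lett.* 17, 1133–1136.

Panchenko, D. (2013). *The Sherrington–Kirkpatrick Model.* Springer.

Pfister, C.-E. (1981). On the symmetry of the Gibbs states in two dimensional lattice systems. *Comm. Math. Phys.* 79, 181–188.

Prakasa Rao, B. L. S. (1969). Estimation of a unimodal density. *Sankhyā A* 31, 23–36.

Reiß, M. and Schmidt-Hieber, J. (2020). Nonparametric Bayesian analysis of the compound Poisson prior for support boundary recovery. *Ann. Statist.* 48, 1432–1451.

Salomond, J.-B. (2014). Concentration rate and consistency of the posterior distribution for selected priors under monotonicity constraints. *Electron. J. Stat.* 8, 1380–1404.

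Schwartz, L. (1965). On Bayes procedures. *Z. Wahrsch. Verw. Gebiete* 4, 10–26.

---

# Supplement

Write $\lambda=\log n$ and $\delta=\delta_n$, so that $n\delta^3=\lambda$. Let $N$ be the counting measure of the sample. Positive constants $c,C$ do not depend on $n$, and all statements are for large $n$.

For a function $F$ on an interval, $\|F\|_{BV}$ is its supremum norm plus its total variation. This norm is submultiplicative. Integration by parts gives

$$
\Big|\int F\,dY\Big|\le\|F\|_{BV}\operatorname{osc}(Y), \tag{S1}
$$

where $\operatorname{osc}(Y)=\sup Y-\inf Y$. Integrals against Brownian paths are defined by the same integration by parts.

## S1 Proof of Proposition 1

Before reweighting, $\sum_j\theta_jz_j\delta_{\theta_j}$ is a gamma random measure with shape $\alpha$, unit rate and total mass $S$. Its normalization is $\mathrm{DP}(\alpha)$ and is independent of $S$. With $f=\Lambda/S$, the weight factorizes as $S^ne^{-(n-1)S}\prod_if(X_i)$. This proves (i).

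For (ii), the prior law of the jumps in $I$ has density proportional to $\exp\{-\sum_{\theta_j\in I}(\theta_j-1)z_j\}$ with respect to a gamma random measure with shape $\alpha|_I$ and unit rate. Moreover,

$$
\sum_{\theta_j\in I}\theta_jz_j=\int_I\Lambda+u\Lambda(u)-v\Lambda(v). \tag{S2}
$$

The conditioning fixes $\Lambda(u)$, $\Lambda(v)$ and $\Lambda$ outside $I$. The remaining factors multiply to $e^{\ell_I(\Lambda)}$. Under the reference gamma measure, the normalized jump measure is $\mathrm{DP}(\alpha|_I)$ and is independent of the sum. ∎

## S2 Proof of Theorem 1

Choose $J=[t_-,t_+]\subset\mathcal U$ with $J_0$ in its interior. The event $|S-1|>\delta$ has probability at most $e^{-cn\delta^2}$, so it suffices to prove the bound for $\Lambda$ under $\widetilde\Pi_n$.

*Consistency and counts.* Under (A3), the posterior mass outside any weak neighborhood of $f_0$ is almost surely exponentially small in $n$ (Schwartz, 1965; Ghosal and van der Vaart, 2017, Chapter 6). A monotone density at a point lies between its averages over short intervals to the left and to the right. Hence, for each fixed $c_0>0$, the complement of

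$$
\mathcal C=\Big\{\sup_J|\Lambda-f_0|\le c_0\Big\}
$$

has exponentially small mass. For small $c_0$, $\mathcal C$ is contained in

$$
\mathcal C_0=\{\Lambda(t_+)\ge f_0(t_+)/2,\ \Lambda(t_-)\le2f_0(t_-)\}.
$$

Bernstein's inequality and a union bound over the grid $n^{-1}\mathbb Z$ show that, with probability tending to one,

$$
|N(I)-nP_0(I)|\le C\big(\sqrt{n|I|\lambda}+\lambda\big)\quad\text{for all intervals }I\subset J. \tag{S3}
$$

We work on this event. The bound is $O(n\delta^2)$ when $|I|=O(\delta)$, and every grid cell contains $O(\lambda)$ observations.

*Moving mass between two blocks.* Let $h$ be the smallest multiple of $1/n$ with $h\min_J|f_0'|\ge2\delta$. Take grid points $m<v\le m+h$ such that $u=m-2h$ and $v$ lie in $J$. Put

$$
I=(u,v],\qquad I_1=(u,u+h],\qquad I_2=(m,v],\qquad z=\Lambda(m)-\Lambda(v).
$$

We claim that, for a large constant $A$,

$$
\widetilde\Pi_n\big(\mathcal C_0\cap\{z\ge\delta,\ \Lambda(v-1/n)\ge f_0(u)+A\delta\}\big)\le n^{-3}. \tag{S4}
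$$

Condition on the jumps outside $I_1\cup I_2$, on the sum $D$ of the jumps in $I_1\cup I_2$, and on the normalized jump measures on $I_1$ and on $I_2$. This determines whether $\mathcal C_0$ occurs. Suppose that it does, so that $D\le C$.

Now $\Lambda=\Lambda_z$ is affine in $z\in(0,D)$, with $\partial_z\Lambda_z=\varphi$. The function $\varphi$ vanishes outside $I$, increases to one on $I_1$, equals one on $(u+h,m]$, and decreases on $I_2$. By Proposition 1(ii), the conditional law of $z/D$ is $\mathrm{Beta}(\alpha(I_2),\alpha(I_1))$ reweighted by $e^{\ell_I(\Lambda_z)}$.

The values of $z$ in the event (S4), if there are any, form an interval $[z_*,D)$ with $z_*\ge\delta$. For $z\ge z_*-\delta/2$ we have

$$
\Lambda_z\ge y:=f_0(u)+(A-1)\delta\quad\text{on }(u,v-1/n].
$$

Each set $\{\varphi>r\}$, $0<r<1$, is a subinterval of $I$ of length at least $h$. By (S3),

$$
\partial_z\ell_I(\Lambda_z)\le\int_0^1\left\{\frac{N(\varphi>r)}{y}-n\,|\{\varphi>r\}|\right\}dr+C\lambda\le-(cA-C)\,n\delta^2 .
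$$

The term $C\lambda$ accounts for the last grid cell, and $c,C$ do not depend on $A$. Thus, on $[z_*-\delta/2,z_*-\delta/4]$, $\ell_I$ exceeds its supremum over $[z_*,D)$ by at least $(cA-C)\lambda/4$.

Both beta parameters lie in $[c/n,1]$, so the beta density is at least $c/n$. The beta probability that $z\in[z_*-\delta/2,z_*-\delta/4]$ is therefore at least $n^{-2}$. The conditional probability of $z\ge z_*$ is then at most $n^2e^{-(cA-C)\lambda/4}$, which proves (S4).

*Upper deviations.* A union bound over the $O(n^2)$ pairs $(m,v)$ excludes all the events in (S4), at a cost $O(n^{-1})$. Suppose that $\mathcal C$ holds and $\Lambda(t)>f_0(t)+A'\delta$ for some $t\in J_0$.

Start at the last grid point not exceeding $t$ and move right in steps of length $h$. At each step where $\Lambda$ falls by less than $\delta$, the excess $\Lambda-f_0$ grows by at least $\delta$. If $c_0$ is small, $\mathcal C$ prevents this from continuing to the end of $J$. Let $m$ be the starting point of the first step on which $\Lambda$ falls by at least $\delta$. Let $v$ be the first grid point after $m$ with $\Lambda(m)-\Lambda(v)\ge\delta$. Then

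$$
\Lambda(v-1/n)>\Lambda(m)-\delta\ge f_0(u)+(A'-C)\delta .
$$

For large $A'$, this is one of the excluded events.

*Lower deviations.* Reverse the roles of left and right. Take $m-h\le u<m$, $v=m+2h$, $I_2=(u,m]$, $I_1=(v-h,v]$ and $z=\Lambda(u)-\Lambda(m)$. The event to exclude is

$$
\{z\ge\delta,\ \Lambda(u+1/n)\le f_0(v)-A\delta\}.
$$

Now $\partial_z\Lambda_z=-\varphi$, with $\varphi$ of the same shape as before. For $z\ge z_*-\delta/2$ and $y=f_0(v)-(A-1)\delta$,

$$
\partial_z\ell_I(\Lambda_z)\le\int_0^1\left\{n\,|\{\varphi>r\}|-\frac{N(\varphi>r)}{y}\right\}dr+C\lambda\le-(cA-C)\,n\delta^2 .
$$

So the analogue of (S4) holds. If $\Lambda(t)<f_0(t)-A'\delta$, moving left from the first grid point at or after $t$ produces one of these events. ∎

## S3 Reduction to a Local Gibbs Measure

Fix $t_0\in\mathcal U$, and let $\gamma\in(0,1]$ be a Hölder exponent for $f_0'$ and $a$ near $t_0$. Put

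$$
p=f_0(t_0),\qquad w=\frac{r_n}{|f_0'(t_0)|},\qquad \beta=\frac{nr_n^2w}{p}=4\lambda .
$$

Then $\log(1/w)=\beta/12+O(\log\lambda)$. Let $L$ be an integer with $\lambda\le L\le2\lambda^9$, and let $A_0$ be a fixed positive integer.

A *path* is a nondecreasing, right-continuous step function $\phi$ on $[-L,L]$, with jump points $s_1<\dots<s_k$ and values $y_0<\dots<y_k$, such that

$$
|y_0+L|\le A_0,\qquad |y_k-L|\le A_0 . \tag{S5}
$$

Write $g(s)=\phi(s)-s$ and $\bar g=(2L)^{-1}\int g$. Every path satisfies $\|g\|_{BV}\le CL$.

Fix a smooth $\psi:(0,\infty)\to(0,1]$ with $\psi(x)=x$ for $x\le1/2$ and $\psi(x)=1$ for $x\ge1$. Define

$$
\nu(y)=\psi(n^3y)/y,\qquad \kappa(s)=w\,a(t_0+ws).
$$

Given a probability measure $q$ on the endpoint pairs satisfying (S5), define a measure $R$ whose restriction to paths with $k\ge1$ jumps is

$$
R(d\phi)=q(dy_0,dy_k)\prod_{j=1}^{k-1}dy_j\prod_{j=1}^k\kappa(s_j)\,\nu(y_j-y_{j-1})\,ds_j .
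$$

Since $\nu\le2n^3$ and $\int_0^{CL}\nu\le C\lambda$,

$$
R\{k\text{ jumps}\}\le2n^3\,\frac{(CLw\lambda)^k}{k!}. \tag{S6}
$$

Let $B$ be a standard Brownian motion on $[-L,L]$ with $B(-L)=0$, and let $\xi\in\mathbb R$. Put

$$
\mathsf B(s)=B(s)+\frac{s+L}{2L}\{\xi-B(L)\},\qquad
H(\phi,B)=\sqrt\beta\int g\,d\mathsf B-\frac\beta2\int g^2 .
$$

The local Gibbs measure is $\mu_B(d\phi)=Z(B)^{-1}e^{H(\phi,B)}R(d\phi)$, where $Z(B)$ is the normalizing constant.

**Lemma S1 (Gaussian reduction).** *Let $\mathcal O$ be generated by the observations outside $I=(t_0-Lw,t_0+Lw]$. For sufficiently large $A_0$, there are $\mathcal O$-measurable $q$ and $\xi$, with $P_0(|\xi|\le L^{2/3})\to1$, and a Brownian motion $B$ independent of $\mathcal O$, with the following property. Given the data and $B$, draws $f\sim\Pi_n$ and $\phi\sim\mu_B$ can be coupled so that*

$$
\sup_{|s|\le L}\left|\frac{f_0(t_0+ws)-f(t_0+ws)}{r_n}-g(s)\right|\to0\quad\text{in probability}.
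$$

*Proof.* Write $I=(u,v]$ and measure jumps in units of $r_n$.

*Removing small jumps.* Retain each jump of size $y$ in $I$ with probability $\psi(n^3y)$, and let $\Xi$ be the total size of those discarded. Under the prior, the discarded jumps are independent of all the others. Each has size at most $n^{-3}$, so Campbell's formula gives $Ee^{n^2\Xi}\to1$.

The event $\{\Lambda(v)\ge p/2\}$ does not involve the jumps in $I$, and its $\widetilde\Pi_n$-probability tends to one. On it, discarding changes the logarithm of $e^{-(n-1)S}\prod_i\Lambda(X_i)$ by at most $Cn\Xi$. Conditionally on this event, $\widetilde\Pi_n$ is therefore within $o(1)$ in total variation of a product law. Under that law the discarded jumps follow their prior, and the others follow the analogue of $\widetilde\Pi_n$ formed from them alone. Since $\Xi\to0$ in probability, we may replace $\Lambda$ by the function built from the remaining jumps.

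Put $\phi(s)=\{p-\Lambda(t_0+ws)\}/r_n$. We have $S-1=o_P(r_n)$ and

$$
f_0(t_0+ws)=p-r_ns+O\{(Lw)^{1+\gamma}\}.
$$

The displayed difference in the lemma is thus $o_P(1)$ for this $\phi$, and it remains to compare the law of $\phi$ with $\mu_B$.

By Theorem 1, (S5) holds with probability tending to one when $A_0$ is large, and we condition on it. The retained jumps in $I$ form a finite Poisson process under the prior. Write down its density, use (S2), and integrate out the jumps outside $I$. All factors other than $e^{\ell_I(\Lambda)}$ and $\prod_j\kappa(s_j)\nu(y_j-y_{j-1})$ depend only on $(y_0,y_k)$ and $\mathcal O$. The law of $\phi$ is therefore proportional to $e^{\ell_I(\Lambda)}R(d\phi)$ for an $\mathcal O$-measurable $q$.

*Expanding the likelihood.* Uniformly over paths,

$$
\log\frac{\Lambda}{f_0}(t_0+ws)=-\frac{r_n}{p}g(s)+e(s),\qquad \|e\|_{BV}\le C(Lw)^{1+\gamma},
$$

and

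$$
n\int_I\Big\{f_0\log\frac\Lambda{f_0}-\Lambda+f_0\Big\}=-\frac\beta2\int g^2+O\{n(Lw)^{3+\gamma}\}.
$$

Let $Y(s)=(N-nP_0)(u,t_0+ws]$, so that $\operatorname{osc}(Y)=O_P(\sqrt{nLw})$. Since $nw^3$ and $L$ are bounded by powers of $\lambda$, (S1) gives, uniformly over paths,

$$
\ell_I(\Lambda)-\ell_I(f_0)=-\frac{r_n}p\int g\,dY-\frac\beta2\int g^2+o_P(1). \tag{S7}
$$

*Coupling the noise.* Given $\mathcal O$, the $m=N(I)$ observations in $I$ are independent, with distribution function

$$
F_I(t_0+ws)=\frac{s+L}{2L}+O(Lw).
$$

By Komlós, Major and Tusnády (1975), there is a standard Brownian bridge $B^\circ$, on an extended probability space, such that

$$
\sup_{x\in I}\big|N(u,x]-mF_I(x)-\sqrt m\,B^\circ(F_I(x))\big|=O_P(\log m).
$$

We construct it conditionally on $\mathcal O$, so it is independent of $\mathcal O$. Using one more independent normal variable, choose $B$ with

$$
B(s)-\frac{s+L}{2L}B(L)=-\sqrt{2L}\,B^\circ\Big(\frac{s+L}{2L}\Big).
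$$

Put $\xi=-\{m-nP_0(I)\}/\sqrt{npw}$, which is $O_P(\sqrt L)$. We have $m=2Lnpw\{1+O_P(n^{-1/4})\}$. Together with the modulus of continuity of $B^\circ$, this yields

$$
\sup_s\big|Y(s)/\sqrt{npw}+\mathsf B(s)\big|=O_P(n^{-1/7}).
$$

Since $r_n\sqrt{npw}/p=\sqrt\beta$, (S1) shows that the right side of (S7) equals $H(\phi,B)+o_P(1)$, uniformly over paths. The two laws of $\phi$ are therefore within $o_P(1)$ in total variation. ∎

## S4 Analysis of the Local Gibbs Measure

In this section $q$ and $\xi$ are fixed, with $|\xi|\le L^{2/3}$, and all estimates are uniform in them. The symbol $E$ denotes expectation over $B$. Brackets $\langle\cdot\rangle$ denote expectation over independent paths $\phi,\phi^\ast$ drawn from $\mu_B$, with errors $g,g^\ast$.

For a path, let $d_0,\dots,d_k$ be the lengths of its constancy intervals. Let $e_0,\dots,e_k$ be the values of $g$ at their midpoints.

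**Lemma S2 (Regular staircase).** *We have $E\langle k+\int g^2\rangle\le CL$ and*

$$
E\Big\langle\sum_{i=0}^kd_i\{(d_i-1)^2+e_i^2\}\Big\rangle=o(L). \tag{S8}
$$

*Proof.* Put $\varepsilon=\beta^{-1/4}$.

*The noise term.* Let $\Omega$ be one plus the largest oscillation of $\mathsf B$ on the $2L$ unit intervals that partition $[-L,L]$. Gaussian tail bounds give $E\Omega^2\le C\log L$. On each unit interval, $\sup|g|$ is at most the integral of $|g|$ plus the variation of $g$. The variations sum to at most $CL$. By (S1),

$$
\Big|\int g\,d\mathsf B\Big|+|\xi\bar g|\le C\Omega\Big(L+\int|g|\Big). \tag{S9}
$$

The arithmetic–geometric mean inequality then gives

$$
\Big|H+\frac\beta2\int g^2\Big|\le\varepsilon\beta\int g^2+\Theta,\qquad
\Theta=CL\big(\sqrt\beta\,\Omega+\Omega^2/\varepsilon\big). \tag{S10}
$$

Because $\log L=O(\log\beta)$, we have $E\Theta=o(\beta L)$.

*A lower bound on $Z$.* Let $M=L-A_0-1$. Consider the paths whose intermediate values are within $\varepsilon$ of the integers $-M,\dots,M$, and whose jump points are within $\varepsilon$ of $-M-\frac12,\dots,M+\frac12$. They have at most $2L$ jumps, with sizes between $1/2$ and $2A_0+2$. Their $R$-mass is thus at least $(cw\varepsilon^2)^{2L}$. They also satisfy $\int g^2\le L/6+C\varepsilon L+C$. By (S10),

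$$
\log Z(B)\ge-\frac{\beta L}6-\frac{\beta L}{12}-o(\beta L)-\Theta=-\frac{\beta L}4-o(\beta L)-\Theta . \tag{S11}
$$

*An upper bound on the energy.* We have $we^{\beta/12}\le C\lambda^{1/3}$, and $e^{\varepsilon\beta/12}$ exceeds every power of $\lambda$. Hence (S6) gives

$$
\int e^{(1-\varepsilon)\beta k/12}\,dR\le Cn^3 .
$$

By Jensen's inequality,

$$
\Big\langle(1-\varepsilon)\frac{\beta k}{12}-H\Big\rangle\le\log\frac{Cn^3}{Z(B)} .
$$

Put $\mathcal E=\frac12\int g^2+\frac k{12}$. Combining the last display with (S10) and (S11) yields

$$
E\langle\mathcal E\rangle\le L/4+o(L).
$$

This proves the first assertion.

Finally, $\int g^2=\sum_i(d_i^3/12+d_ie_i^2)$ and $\sum_id_i=2L$. Since $d^3-3d+2=(d-1)^2(d+2)$,

$$
\mathcal E-\frac L4+\frac1{12}=\sum_{i=0}^k\left\{\frac{(d_i-1)^2(d_i+2)}{24}+\frac{d_ie_i^2}2\right\}.
$$

Taking expectations gives (S8). ∎

On the $i$th constancy interval, write $g(s)=e_i+d_iV_\phi(s)$. Here $V_\phi$ decreases linearly from $1/2$ to $-1/2$. If $s$ is uniform on $[-L,L]$, then $V_\phi(s)$ is exactly uniform on $(-1/2,1/2)$, for every path. Also $\bar g=(2L)^{-1}\sum_id_ie_i$. Therefore (S8) implies

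$$
E\Big\langle\frac1{2L}\int(g-V_\phi)^2\Big\rangle\to0,\qquad E\langle\bar g^2\rangle\to0 . \tag{S12}
$$

**Lemma S3 (Collapse on average).** *We have $E\big\langle(2L)^{-1}\int(g-g^\ast)^2\big\rangle\to0$.*

*Proof.* We use Gaussian integration by parts in the following form (Panchenko, 2013, Section 1.2). Let $X$ be a centered Gaussian field with bounded covariance $K$. If the Gibbs measure has density proportional to $e^{\sqrt\beta X}$ with respect to a fixed finite measure, then

$$
E\langle X(\phi)\rangle=\sqrt\beta\,E\langle K(\phi,\phi)-K(\phi,\phi^\ast)\rangle .
$$

Take $X(\phi)=\int(g-\bar g)\,dB=\int g\,d\mathsf B-\xi\bar g$. The difference $H-\sqrt\beta X$ is bounded and does not depend on $B$, so

$$
E\langle X\rangle=\frac{\sqrt\beta}2\,E\Big\langle\int\{(g-\bar g)-(g^\ast-\bar g^\ast)\}^2\Big\rangle .
$$

By (S9), the Cauchy–Schwarz inequality and Lemma S2, the left side is at most $CL\sqrt{\log L}$. Hence

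$$
E\Big\langle\frac1{2L}\int(g-g^\ast)^2\Big\rangle\le C\sqrt{\frac{\log L}{\beta}}+C\,E\langle\bar g^2\rangle\to0 . \qquad ∎
$$

These conclusions are averages over $s$. They do not exclude that the point $s=0$ is exceptional, for instance that it always falls at the middle of a step. The next lemma rules this out.

**Lemma S4 (Approximate translation invariance).** *Let $L=\lceil\lambda^9\rceil$. Under $E\langle\cdot\rangle$, the total variation distance between the laws of $(g(\sigma),g^\ast(\sigma))$ and $(g(0),g^\ast(0))$ tends to zero, uniformly for $|\sigma|\le2\lambda$.*

*Proof.* Fix a smooth function $\chi$ that equals one on $[-1/4,1/4]$ and vanishes outside $[-1/2,1/2]$. Put

$$
\tau(s)=\sigma\chi(s/L),\qquad \eta=|\sigma|/L,\qquad T_\rho(s)=s+\rho\tau(s)\quad(|\rho|\le1).
$$

Each $T_\rho$ is an increasing diffeomorphism that fixes $\pm L$ and the endpoint values of every path. Define

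$$
\phi_\rho=T_\rho\circ\phi\circ T_\rho^{-1},\qquad B_\rho(T_\rho s)=\int_{-L}^s\sqrt{T_\rho'}\,dB .
$$

Then $B_\rho$ is again a standard Brownian motion.

*A relative entropy identity.* Let $\mu_B^\rho$ be the pullback of $\mu_{B_\rho}$ under the bijection $\phi\mapsto\phi_\rho$. A change of variables gives

$$
\frac{d\mu_B^\rho}{d\mu_B}=\frac{Z(B)}{Z(B_\rho)}\,e^{\mathcal D_\rho},\qquad
\mathcal D_\rho=H(\phi_\rho,B_\rho)-H(\phi,B)+\log\mathcal J_\rho,
$$

where

$$
\mathcal J_\rho=\prod_{j=1}^{k-1}T_\rho'(y_j)\prod_{j=1}^kT_\rho'(s_j)\,\frac{\kappa(T_\rho s_j)}{\kappa(s_j)}\,\frac{\nu(T_\rho y_j-T_\rho y_{j-1})}{\nu(y_j-y_{j-1})}.
$$

By (S6), (S10) and (S11), $\log Z(B)$ is integrable. Its mean equals that of $\log Z(B_\rho)$. Therefore

$$
E\,\mathrm{KL}(\mu_B\,\|\,\mu_B^{1})+E\,\mathrm{KL}(\mu_B\,\|\,\mu_B^{-1})=-E\langle\mathcal D_1+\mathcal D_{-1}\rangle . \tag{S13}
$$

The terms of first order in $\rho$ cancel on the right side. We now bound what remains.

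*The Jacobian.* We have $T_\rho y_j-T_\rho y_{j-1}=(y_j-y_{j-1})(1+\rho c_j)$, with $|c_j|\le C\eta$ and $c_j$ independent of $\rho$. The first two derivatives of $x\mapsto\log\nu(e^x)$ are bounded uniformly in $n$. Using the Hölder continuity of $a$ for the factors involving $\kappa$, we obtain

$$
|\log\mathcal J_1+\log\mathcal J_{-1}|\le Ck\{\eta^2+(w|\sigma|)^\gamma\}.
$$

*The energy.* Put $G_\rho=g+\rho(\tau\circ\phi-\tau)$, so that $\phi_\rho(T_\rho s)-T_\rho s=G_\rho(s)$. Then

$$
\begin{aligned}
H(\phi_\rho,B_\rho)={}&\sqrt\beta\int G_\rho\sqrt{T_\rho'}\,dB-\frac\beta2\int G_\rho^2\,T_\rho'\,ds\\
&+\frac{\sqrt\beta}{2L}\Big(\int G_\rho T_\rho'\,ds\Big)\Big(\xi-\int\sqrt{T_\rho'}\,dB\Big).
\end{aligned}
$$

The function $G_\rho$ is affine in $\rho$, with

$$
|\partial_\rho G_\rho|\le C\eta|g|,\qquad \|G_\rho\|_{BV}\le CL,\qquad \|\partial_\rho G_\rho\|_{BV}\le C\eta L .
$$

For $j=0,1,2$, the $j$th derivatives in $\rho$ of $T_\rho'$ and $\sqrt{T_\rho'}$ have $BV$ norm at most $C\eta^j$. By (S1),

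$$
\big|\partial_\rho^2H(\phi_\rho,B_\rho)\big|\le C\eta^2\Big\{\sqrt\beta\,L\,\big(\|B\|_\infty+|\xi|\big)+\beta\int g^2\Big\}.
$$

We have $E\|B\|_\infty\le C\sqrt L$ and $\eta\le2\lambda/L$. By Lemma S2, the right side of (S13) is at most

$$
C\eta^2\big(\sqrt\beta\,L^{5/3}+\beta L\big)+CL(w\lambda)^\gamma=O(\lambda^{-1/2}).
$$

*Conclusion.* Both terms on the left of (S13) are nonnegative. Pinsker's inequality gives $E\|\mu_B-\mu_B^1\|_{TV}\to0$, and the same follows for pairs of independent draws.

If $\phi\sim\mu_B^1$, then $\phi_1\sim\mu_{B_1}$, and the error of $\phi_1$ at $\sigma=T_1(0)$ is $T_1(\phi(0))-\sigma$. Since $B_1$ has the law of $B$, the law of $(g(\sigma),g^\ast(\sigma))$ is within $o(1)$ of the law of

$$
\big(T_1(\phi(0))-\sigma,\ T_1(\phi^\ast(0))-\sigma\big),
$$

both taken under $E\langle\cdot\rangle$. This pair equals $(g(0),g^\ast(0))$ unless $|\phi(0)|$ or $|\phi^\ast(0)|$ exceeds $L/4$. By monotonicity, $|\phi(0)|>L/4$ forces $\int g^2\ge cL^3$. By Lemma S2, that event has probability $O(L^{-2})$. ∎

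## S5 Proofs of Theorem 2 and Propositions 2–4

**Proof of Theorem 2.** Let $f,f^\ast$ be conditionally independent posterior draws. Put

$$
\Delta(s)=\frac{f_0(t_0+ws)-f(t_0+ws)}{r_n},
$$

and define $\Delta^\ast$ from $f^\ast$ in the same way. For a bounded Lipschitz function $F$ on $\mathbb R^2$, let $m_n(s)$ be the expectation of $F(\Delta(s),\Delta^\ast(s))$ over the data and both draws.

We apply the coupling of Lemma S1 independently to the two draws. Because $B$ is independent of $\mathcal O$, the results of Section S4 apply conditionally on $\mathcal O$, on the event $|\xi|\le L^{2/3}$. Write $L_1=\lceil\lambda\rceil$.

With $L=\lceil\lambda^9\rceil$, Lemmas S1 and S4 give

$$
\sup_{|s|\le L_1}|m_n(s)-m_n(0)|\to0 .
$$

With $L=L_1$, Lemmas S1 and S3 and (S12) give

$$
\frac1{2L_1}\int_{-L_1}^{L_1}m_n(s)\,ds\to E\,F(V,V).
$$

Hence $(\Delta(0),\Delta^\ast(0))\Rightarrow(V,V)$. In particular, $\Delta(0)-\Delta^\ast(0)\to0$ in probability.

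For a posterior median $\hat f_n(t_0)$, the symmetrization inequality gives

$$
\Pi_n\{|f(t_0)-\hat f_n(t_0)|>\epsilon r_n\}\le2\,(\Pi_n\otimes\Pi_n)\{|\Delta(0)-\Delta^\ast(0)|>\epsilon\}\xrightarrow{P_0}0 .
$$

This is the second assertion. The first follows from $\Delta(0)\Rightarrow V$ and the symmetry of $V$.

Every nonincreasing density satisfies $f(t_0)\le1/t_0$. By Theorem 1, the posterior mean therefore differs from the median by at most

$$
\epsilon r_n+Cr_n\,\Pi_n\{|f(t_0)-\hat f_n(t_0)|>\epsilon r_n\}+O_{P_0}(n^{-1})
$$

with probability tending to one. As $\epsilon$ is arbitrary, the difference is $o_{P_0}(r_n)$. Both assertions thus hold for the mean as well. ∎

**Proof of Proposition 2.** Let $L=\lceil\lambda\rceil$, and write $w(t)$ for the value of $w$ at $t_0=t$. Let $Y_n(t)$ be the average of $|f-f_0|/\delta$ over the interval $[t-Lw(t),t+Lw(t)]$.

For every path, $(2L)^{-1}\int|V_\phi|=1/4$. Lemma S1 and (S12) therefore show that, for each $t\in J_0$,

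$$
Y_n(t)\to\tfrac14\{4f_0(t)|f_0'(t)|\}^{1/3}
$$

in probability, jointly over the data and the draw. By Theorem 1, with probability tending to one, $|f-f_0|\le C\delta$ on a neighborhood of $J_0$. Bounded convergence then gives

$$
\int_{J_0}Y_n\to\frac14\int_{J_0}(4f_0|f_0'|)^{1/3}\quad\text{in probability}.
$$

Finally, $L\sup_{J_0} w\to0$ and $w(t)/\delta$ is a fixed positive continuous function. By Fubini's theorem, on the same event,

$$
\int_{J_0}Y_n=\delta^{-1}\int_{J_0}|f-f_0|+o(1). \qquad ∎
$$

**Proof of Proposition 3.** The deduction follows Proposition 5 of Han, Kobayashi and Sugasawa (2026). Fix $\epsilon>0$. With probability tending to one, the interval $\hat f_n(t_0)\pm\epsilon r_n$ has posterior probability greater than $\max(1-\zeta/2,\zeta)$.

On that event it contains the equal-tailed interval. It also meets every shortest interval, and such an interval has length at most $2\epsilon r_n$. In either case, $I_n$ dilated by a fixed factor lies within $C\epsilon r_n$ of $\hat f_n(t_0)$. By Theorem 2, the upper limit of the coverage is at most $P(|V|\le C\epsilon)\le2C\epsilon$. Now let $\epsilon\downarrow0$. ∎

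**Proof of Proposition 4.** By Theorem 1, the posterior median is within $C\delta$ of $f_0$ throughout a neighborhood of $t_0$, with probability tending to one. Hence $\hat b_n\to|f_0'(t_0)|$ and $\hat r_n/r_n\to1$ in probability. By Theorem 2, the coverage tends to $P\{|V|\le(1-\zeta)/2\}=1-\zeta$. ∎
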